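# A dichotomy for probabilistic queries with disequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of computing the probability that a fixed Boolean query holds in a database whose facts are present independently. Dalvi and Suciu [9] proved that this problem is either in polynomial time or #P-hard for every union of conjunctive queries. When a query may also require two elements to be distinct, only special classes have been classified. We prove the dichotomy for all unions of conjunctive queries with disequalities, allowing self-joins, constants and relations of any arity. We give an algorithm that decides which case holds. Hardness already holds when all probabilities lie in $\{1/4,1/2,1\}$ and all but a bounded number of elements have bounded degree. The hardness proof adapts the interpolation of virtual gadgets that Govorov, Cai and Dyer [13] developed for graph homomorphisms.

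## 1 Introduction

Probabilistic query evaluation goes back to Grädel, Gurevich and Hirsch [14] and is the basic computational problem of probabilistic databases. An instance $I$ is a finite set of facts, and each fact $f$ has a probability $\pi(f)$. A random subinstance $W$ keeps each fact independently with its probability. For a fixed Boolean query $Q$, the problem $\mathrm{PQE}(Q)$ asks for $\Pr[W\models Q]$. If $Q$ is monotone and $\mathcal M$ is its family of minimal models, the complementary probability is the partition function

$$
Z_{\mathcal M}(I,\pi)=\sum_{\substack{W\subseteq I\\ W\text{ contains no member of }\mathcal M}}\ \prod_{f\in W}\pi(f)\prod_{f\in I\setminus W}(1-\pi(f)).
$$

Many counting problems have this form. The conjunctive query $R(x)\wedge S(x,y)\wedge T(y)$, with variables existentially quantified, yields the independent sets of a bipartite graph. Disequalities give much more. For example,

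$$
\big(S(x,y)\wedge S(x,y')\wedge y\ne y'\big)\ \vee\ \big(S(x,y)\wedge S(x',y)\wedge x\ne x'\big)
$$

yields the matchings of a bipartite graph, although each disjunct alone is easy. Unions of conjunctive queries (UCQs) with disequalities express exactly the monotone queries whose minimal models have bounded size. They can say that a fixed graph occurs as a subgraph, that some vertex has degree at least $k$, or that a UCQ has at least $k$ answers.

Dalvi and Suciu classified conjunctive queries without self-joins [8], and then all UCQs [9]. Kenig and Suciu [15] showed that the hard UCQs remain hard with probabilities in $\{1/2,1\}$. Amarilli and Ceylan [2] extended the dichotomy to homomorphism-closed queries on binary signatures, and the unweighted problem was studied in [1, 3]. All these queries are preserved under homomorphisms, and disequalities destroy that property.

Beyond homomorphism-closed queries the results are partial. Olteanu and Huang treated restricted conjunctive queries with disequalities [16] and with order comparisons [17]. Fink and Olteanu [11] treated restricted queries with negation. One can also regard $\ne$ as an ordinary relation and apply [9], as is done in [4]. This is only a sufficient condition for tractability, and it fails for each of the two easy disjuncts above. To our knowledge, the existence of a dichotomy for UCQs with disequalities has been open.

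Our main contribution is such a dichotomy, together with an algorithm that decides it. The proof does not use [9] or [15].

For hardness, we cannot rely on gluing many gadgets at one element, since a disequality can forbid large degrees. We work with chains and junctions of degree at most three. We also allow only three probabilities, whereas our reduction needs arbitrary weights, including negative ones. Here we use the idea of Govorov, Cai and Dyer [13]. The matrix of a path of length $n\ge1$ has a formula that also makes sense at $n=0$, where it is the inverse of a vertex weight. No gadget has this matrix, but interpolation simulates it. Alternating this virtual path with a second vertex weight produces arbitrary powers of the ratio of the two weights.

For tractability, the difficulty comes from disconnected minimal models, which permit a few occurrences of a structure but not many. We name the elements at which these few occurrences lie and sum over their values. Naming creates new disconnected conditions, and the process need not stop. If each element has at most one successor, for example, we may go on naming successors forever. We show that after a bounded number of rounds, either a hard connected condition has appeared or the problem splits into problems of smaller arity. Hard terms may cancel in the resulting sum, as they do in the Möbius inversion of [9]. We show that either they all cancel or the query is hard.

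## 2 Preliminaries

Fix a finite relational signature and an infinite set of *elements*. A *fact* is an expression $R(a_1,\dots,a_k)$ in which the $a_i$ are elements. Probabilities are rational, and giving a fact probability $0$ is the same as omitting it. The query is fixed, and reductions are polynomial-time Turing reductions.

Let $C$ be a finite set of elements, called *constants*. The other elements are *free* over $C$, and a fact with no free element is *ground*. A *$C$-copy* of a set of facts is its image under a permutation of the elements that fixes $C$ pointwise. Two facts are adjacent if they share a free element. This divides a set of facts into *components*, and a ground fact is a component by itself. A set of facts *avoids* $N$ if it mentions no element of $N$.

**Definition 2.1.** A *system* over $C$ is a family $\mathcal M$ of nonempty finite sets of facts, called *patterns*, with three properties: no pattern contains another, every $C$-copy of a pattern is a pattern, and the number of free elements in a pattern is bounded.

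The *support* of $\mathcal M$ is the union of its patterns. Its *width* is the largest number of free elements in a fact of the support. For a finite or infinite set $W$ of facts, $\chi_{\mathcal M}(W)$ is $1$ if $W$ contains no pattern, and $0$ otherwise.

A system has finitely many patterns up to $C$-copies, and is specified by a list of representatives. Throughout, $\ell\ge1$ bounds the number of free elements in a pattern.

A *UCQ with disequalities* is a finite disjunction of existentially quantified conjunctions of relational atoms and disequalities between variables or constants. Every variable must occur in a relational atom. Unless the query $Q$ is always true, its minimal models form a system $\mathcal M$ over its constants, and $\Pr[W\models Q]=1-Z_{\mathcal M}(I,\pi)$.

**Definition 2.2.** The problem $\mathrm{EVAL}(\mathcal M)$ is to compute $Z_{\mathcal M}(I,\pi)=\mathbb E\,\chi_{\mathcal M}(W)$, given $(I,\pi)$. The problem $\mathrm{EVAL}^{(\Delta)}_{p,p'}(\mathcal M)$ is its restriction to inputs in which all probabilities lie in $\{p,p',1\}$ and at most $\Delta$ elements occur in more than $\Delta$ facts.

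**Definition 2.3.** A system is *connected* if each pattern has one component. Its *blocks* are the classes of the equivalence relation on all facts generated by lying in a common pattern. A block is *rooted* if its facts have a common free element. A connected system is *rooted* if the block of every non-ground fact is rooted.

In a connected system, each ground fact is a block by itself. The only hardness result we import is the following.

**Theorem 2.4** (Dagum and Luby [7]). *Counting perfect matchings in $3$-regular bipartite graphs is #P-hard.*

## 3 Dichotomy for queries with disequalities

**Theorem 3.1.** *For every UCQ with disequalities $Q$, the problem $\mathrm{PQE}(Q)$ is either in polynomial time or #P-hard.*

We prove a stronger statement. Fix distinct rationals $p,p'\in(0,1)$. Call $\mathcal M$ *tractable* if $\mathrm{EVAL}(\mathcal M)$ is in polynomial time. Call it *hard* if $\mathrm{EVAL}^{(\Delta)}_{p,p'}(\mathcal M)$ is #P-hard for some $\Delta$.

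**Theorem 3.2.** *Every system is tractable or hard. There is an algorithm, independent of $p$ and $p'$, that takes a system and correctly declares it tractable or hard.*

For connected systems the criterion is a short recursion (Lemma 5.1). For general systems it is a finite list of tests, and we do not bound the time needed to run them. For UCQs without disequalities, the set $\{1/2,1\}$ of [15] is smaller than ours. We do not settle whether it suffices in general.

Section 4 gives the two sources of hardness. Section 5 shows that a system is tractable when neither applies. Appendix A contains Lemmas A.1 and A.2, which are used along the way.

## 4 Hardness proof

**Theorem 4.1.** *A connected system that is not rooted is hard.*

In Sections 4.1–4.3, $\mathcal M$ is such a system over $C$.

### 4.1 Gadgets: sites and junctions

By Lemma A.1, some non-ground fact $f$ lies in the same block as a copy $f'$ that shares no free element with it. Choose a sequence of patterns leading from $f$ to $f'$, with consecutive patterns intersecting, and let $Y$ be their union.

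Form a chain from $C$-copies $Y_1,\dots,Y_{5\ell}$ of $Y$, where $Y_i$ leads from $f_{i-1}$ to $f_i$. The copies $Y_i$ and $Y_{i+1}$ share exactly the free elements of $f_i$, and nonconsecutive copies share no free elements. For $1\le a\le5$, put

$$X_a=Y_{(a-1)\ell+1}\cup\dots\cup Y_{a\ell}.$$

Facts in $X_1\cup X_5$ are *outer*, and the others are *inner*. A connected subset of the chain that meets both $Y_1\cup\dots\cup Y_i$ and $Y_{i+1}\cup\dots\cup Y_{5\ell}$ contains a free element of $f_i$. Hence a connected subset with at most $\ell$ free elements has two properties:

- **(L1)** It does not meet both $X_a$ and $X_b$ when $b\ge a+2$.
- **(L2)** If it contains an inner fact, it contains no free element of $f_0$ or $f_{5\ell}$.

We next find a single fact through which all dependence along the chain passes. This parallels the use of final queries in [15].

A *pinning* deletes some facts of $X_3$ and makes a set $D$ of other facts of $X_3$ certain. Its *residual patterns* are the minimal sets of the form $M\setminus D$, where $M$ is a pattern in the chain with no deleted fact. A pinning is *linking* if a sequence of intersecting residual patterns joins $f_0$ to $f_{5\ell}$.

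The empty pinning is linking. By (L1), a pinning of all of $X_3$ is not. Fix a linking pinning with a maximal set of pinned facts, and choose an unpinned fact $e\in X_3$. Both ways of pinning $e$ destroy the link. Also, $D\cup\{e\}$ contains no pattern. Otherwise $\{e\}$ would be a residual pattern, $e$ would lie in no other, and deleting $e$ would preserve the link.

The pinned chain is called a *site*. Give its unpinned inner facts probabilities less than $1$. For $\sigma\subseteq X_1$, $\tau\subseteq X_5$ and $b\in\{0,1\}$, let $\Phi_b(\sigma,\tau)$ be the probability that the site contains no pattern, given that the outer facts present are $\sigma\cup\tau$ and that $e$ is absent ($b=0$) or present ($b=1$).

**Lemma 4.2.** *The unpinned inner facts other than $e$ can be given probabilities in $\{0,p,p'\}$ so that*

$$\Phi_b(\sigma,\tau)=\lambda_b(\sigma)\,\mu_b(\tau),$$

*where $\lambda_0,\lambda_1$ are linearly independent and so are $\mu_0,\mu_1$. These functions are rational and nonnegative, and each is positive exactly on the sets that contain no pattern.*

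*Proof.* Pin $e$ to $b$. By (L1), the patterns inside $X_1$ are still residual patterns, and they join every fact of $X_1$ to $f_0$. The same holds for $X_5$ and $f_{5\ell}$. Since this pinning is not linking, the unpinned facts split into two parts, containing $X_1$ and $X_5$ respectively, such that no residual pattern meets both. This gives the factorization. The positivity claim follows from (L1), because all unpinned inner facts other than $e$ may be absent.

Now give $e$ probability $q$, and put $\Phi=(1-q)\Phi_0+q\Phi_1$. Let $P$ be the generating polynomial of the sets of unpinned facts that contain no residual pattern. By Lemma A.2(a), the variables of $f_0$ and $f_{5\ell}$ occur in the same irreducible factor of $P$. Hence $\Gamma_2(P)\ne0$ for these two variables, by Lemma A.2(b).

Up to a nonzero factor, $\Gamma_2(P)$ is the determinant of a $2\times2$ matrix obtained by multiplying $\Phi$ by a matrix on each side. So some $2\times2$ minor of $\Phi$ is a nonzero polynomial in the inner probabilities. Its degree in each is at most $2$, so it is nonzero at some point with coordinates in $\{0,p,p'\}$. At that point $\Phi$ has rank $2$, which gives both independence claims. ∎

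We fix these probabilities and leave only that of $e$ adjustable.

A *junction* glues $k$ sites at their left ends, by identifying their copies of $f_0$, or at their right ends, by identifying their copies of $f_{5\ell}$. Consider left ends, and let $O$ be the union of the copies $X_1^{(1)},\dots,X_1^{(k)}$. For $\sigma\subseteq O$ and $b\in\{0,1\}^k$, put

$$h(\sigma,b)=\chi_{\mathcal M}(\sigma)\prod_{i=1}^k\lambda_{b_i}\big(\sigma\cap X_1^{(i)}\big).$$

Given probabilities on $O$, the *signature* of the junction is $b\mapsto\mathbb E_\sigma\, h(\sigma,b)$. For right ends we use $X_5$ and $\mu_b$.

**Lemma 4.3.** *With probabilities in $\{0,p,p',1\}$ one can obtain:*

1. *a left and a right junction of two sites whose signatures $B_L,B_R$ are invertible matrices with positive entries;*
2. *a left junction of three sites whose signature $F$, written as $F(y)=\sum_bF(b)\,y_1^{b_1}y_2^{b_2}y_3^{b_3}$, is irreducible over $\mathbb Q$ and involves all three variables.*

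*Proof.* Let $P$ be the generating polynomial of $h$, with a variable for each fact of $O$ and a variable $y_i$ for each $b_i$. The minimal sets on which $h$ vanishes are the patterns inside $O$, and these connect $O$. So the variables of $O$ occur in one irreducible factor, by Lemma A.2(a).

Each $y_i$ occurs in that factor too. Otherwise, changing $b_i$ from $0$ to $1$, with the other bits $0$, would multiply $h$ by a constant. Taking $\sigma\subseteq X_1^{(i)}$ would then show that $\lambda_1$ is proportional to $\lambda_0$.

By Lemma A.2(b), $\Gamma_k(P)\ne0$ for the variables $y_1,\dots,y_k$. Therefore $\Gamma_k$ of the signature is a nonzero polynomial, of degree at most $k$ in each probability.

For $k=2$, choose a point with coordinates in $\{0,p,p'\}$ where it is nonzero. Here $\Gamma_2$ is the determinant, and $\sigma=\emptyset$ contributes positively to every entry. Right ends are treated in the same way. For $k=3$, choose a point with coordinates in $\{0,p,p',1\}$ where it is a nonzero polynomial in $y$, and apply Lemma A.2(b) to $F$. ∎

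A *network* is a collection of sites in which every end belongs to one of these three kinds of junction. By (L2), every pattern in a network lies within one site or within the outer facts of one junction. Write $e_s$ for the copy of $e$ in site $s$, and put $\Lambda_s=\operatorname{diag}(1-\pi(e_s),\pi(e_s))$. Conditioning on the outer facts and the facts $e_s$ gives

$$
Z_{\mathcal M}(\text{network})=\sum_{b\in\{0,1\}^{\text{sites}}}\ \prod_s\Lambda_s(b_s,b_s)\prod_{\text{junctions }J}J\big(b_s:s\in J\big),\tag{4.1}
$$

where $J$ also denotes the signature of the junction. Every free element occurs in a bounded number of facts.

### 4.2 Interpolation using chains of sites

The right side of (4.1) makes sense for any diagonal matrices $\Lambda_s$. We now simulate all of them, following [13]. Related interpolations appear in [5, 10], and the general method is due to Valiant [18].

**Lemma 4.4.** *Suppose the sites of a network are divided into a fixed number of groups. Put $\Lambda_s=\operatorname{diag}(1,z_i)$ in group $i$. The resulting polynomial (4.1) in the $z_i$ can be computed in polynomial time with an oracle for $\mathrm{EVAL}^{(\Delta)}_{p,p'}(\mathcal M)$, for a constant $\Delta$.*

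*Proof.* Let $\Lambda=\operatorname{diag}(1-p,p)$ and $\Lambda'=\operatorname{diag}(1-p',p')$. Two sites can be placed in series by inserting, between the right end of the first and the left end of the second, a right junction, a reversed site with $\pi(e)=p$, and a left junction. This connection has the invertible matrix $B=B_R\Lambda B_L$.

For $n\ge1$ and $j\ge0$, let $\mathcal K_{n,j}$ consist of sites $0,1,\dots,jn$ in series. Sites whose index is divisible by $n$ have $\pi(e)=p'$, and the others have $\pi(e)=p$. The matrix of $\mathcal K_{n,j}$ is

$$
\Lambda'(K_n\Lambda')^j,\qquad\text{where }K_n=B(\Lambda B)^{n-1}=(B\Lambda)^n\Lambda^{-1}.
$$

The last expression is also defined at $n=0$, where it gives $K_0=\Lambda^{-1}$. The virtual gadget $\mathcal K_{0,j}$ thus has the matrix $\Lambda'(\Lambda^{-1}\Lambda')^j$. This is a known nonzero multiple of

$$
\operatorname{diag}\Big(1,\frac{p'}{1-p'}\,\theta^j\Big),\qquad\text{where }\theta=\frac{p'(1-p)}{p(1-p')}.\tag{4.2}
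$$

Replace each site in group $i$ by $\mathcal K_{n,j_i}$, and let $Z_n$ be the resulting value. The oracle supplies $Z_n$ for $n\ge1$. Let $d$ be the total number of occurrences of $K_n$. Then $Z_n$ is a homogeneous polynomial of degree $d$ in the four entries of $(B\Lambda)^n$, with coefficients independent of $n$. This polynomial also defines the virtual value $Z_0$.

Let $v_n$ be the vector of all monomials of degree $d$ in those four entries. Then $v_{n+1}=Sv_n$ for a rational matrix $S$ of order $\binom{d+3}{3}$, computable in polynomial time. The matrix $S$ is invertible because $B\Lambda$ is. By the Cayley–Hamilton theorem, $Z_0$ is a computable linear combination of the values $Z_n$ with $1\le n\le\binom{d+3}{3}$.

Since $\theta>0$ and $\theta\ne1$, the weights (4.2) are distinct for distinct $j$. Let each $j_i$ range from $0$ to the number of sites, and interpolate in the $z_i$. ∎

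If arbitrary probabilities were allowed, ordinary polynomial interpolation would prove this lemma. The virtual gadget is what lets a fixed set of probabilities suffice.

### 4.3 Reduction from perfect matchings

We first choose nonzero rationals $\eta_1,\eta_2,\eta_3$ such that $F(\eta)=0$ and $\partial_iF(\eta)\ne0$ for all $i$. Such a point exists for the following reason. The irreducible polynomial $F$ does not divide $y_1y_2y_3\,\partial_1F\,\partial_2F\,\partial_3F$. Since $F$ is linear in $y_3$, we can solve $F=0$ for $y_3$ and choose generic rational values for $y_1,y_2$.

Put $a_i=(1,\eta_i)^T$, and view $F$ as a trilinear form. Then $F(a_1,a_2,a_3)=0$. Replacing one $a_i$ by any vector not proportional to it gives a nonzero value.

Let $G$ be a $3$-regular bipartite graph with $\nu$ vertices on each side. Color its edges properly with three colors, which takes polynomial time. Place a junction $F$ at every vertex. For an edge of color $i$, join the $i$th positions of its two junctions by four sites, connected by a right, a left and a right junction. By Lemma 4.4, we may give this edge the matrix

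$$
\operatorname{diag}(1,z_i)\,B_RB_L\,\operatorname{diag}(1,t_i)\,B_R\,\operatorname{diag}(1,z_i').
$$

The first column of $B_RB_L$ and the first row of $B_R$ are positive. So we can choose nonzero $z_i,z_i'$ for which this matrix is a known nonzero multiple of

$$a_ia_i^T+t_i\,u_iv_i^T.$$

By invertibility, neither $u_i$ nor $v_i$ is proportional to $a_i$. Let $\kappa_i\ne0$ be the product of the two values of $F$ obtained by replacing $a_i$ with $u_i$ and with $v_i$. Set $t_i=t/\kappa_i$.

Expand (4.1) according to the set of edges that use the second summand. A set contributes zero unless it covers every vertex. A covering set of $\nu$ edges is a perfect matching, and it contributes $t^\nu$. After the known scalar is removed, the coefficient of $t^\nu$ is therefore the number of perfect matchings of $G$. Theorem 4.1 now follows from Theorem 2.4. ∎

### 4.4 Pendant tests

The second source of hardness extracts a connected system from a general one. It is in the spirit of the extraction of terms from linear combinations in [6, 9].

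Let $U$ be a finite set of elements and let $A\subseteq U$. A *pendant at $A$* is a finite set $P$ of facts, none of them ground over $A$. Let $W+P$ be the union of $W$ with an $A$-copy of $P$ whose free elements are fresh, that is, outside $U$ and $W$. Let $W+\omega P$ add infinitely many such copies, with pairwise disjoint free elements. An *extended instance over $U$* is obtained from a set of facts on $U$ by finitely many operations $+\,\omega P$, in which $A$ may vary.

Define $(T_P\psi)(W)=\psi(W+\omega P)$. We apply these operators to functions $\chi_{\mathcal X}$, where $\mathcal X$ is a system whose constants lie in $U$, and to the resulting linear combinations. The choice of fresh elements is then immaterial, and the operators commute. We also have the following.

- **(P)** If $W$ contains $\ell$ $A$-copies of $P$ whose free elements are pairwise disjoint and outside $U$, then $\chi_{\mathcal X}(W+\omega P)=\chi_{\mathcal X}(W)$.

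Indeed, a pattern that meets $k$ new copies has at most $\ell-k$ other elements outside $U$. Its parts in the new copies can be moved into $k$ old copies that avoid those elements. In particular, $\omega P$ can always be replaced by $\ell$ copies of $P$.

Let $\mathcal B$ be a connected system over $A$. A *$\mathcal B$-pendant* is a pendant at $A$ contained in the support of $\mathcal B$. It is *allowed* if it contains no pattern of $\mathcal B$. Let $\mathcal P$ be a finite set representing, up to $A$-copies, all nonempty connected $\mathcal B$-pendants with at most $\ell$ free elements. Define

$$
E_{\mathcal B}=\prod_{P\in\mathcal P\text{ allowed}}T_P\ \prod_{P\in\mathcal P\text{ not allowed}}(1-T_P).
$$

**Lemma 4.5.** *Suppose $\mathcal B$ is hard. If $(E_{\mathcal B}\chi_{\mathcal X})(W)\ne0$ for some $U$ and some extended instance $W$ over $U$, then $\mathcal X$ is hard. The existence of such $U$ and $W$ is decidable.*

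*Proof.* Put $\psi=E_{\mathcal B}\chi_{\mathcal X}$, and let $K$ be a $\mathcal B$-pendant.

If $K$ is allowed, then $\psi(W'+K)=\psi(W')$ for every $W'$. To see this, consider the part of a pattern of $\mathcal X$ that lies in $K$. Its components are copies of allowed members of $\mathcal P$. They can be moved into the copies that the first product in $E_{\mathcal B}$ supplies.

If $K$ is not allowed, it contains a copy of a member of $\mathcal P$ that is not allowed. After adding $\ell|\mathcal P|$ such pendants, we have $\ell$ disjoint copies of one such member $P$. By (P), the factor $1-T_P$ then makes $\psi$ vanish.

We can therefore obtain a set $W^*$ from $W$ by adding as many non-allowed $\mathcal B$-pendants as possible subject to $\psi(W^*)\ne0$. For every $\mathcal B$-pendant $K$,

$$\psi(W^*+K)=\psi(W^*)\,\chi_{\mathcal B}(K).$$

By (P), the left side is a fixed signed sum of values $\chi_{\mathcal X}(G_i+K)$, with each $G_i$ fixed and finite. Give the facts of $G_i$ probability $1$, and take expectations over a random $K$. This computes $Z_{\mathcal B}$ on $\mathcal B$-pendants from $Z_{\mathcal X}$.

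In a general input for $\mathcal B$, facts outside the support can be discarded, and a ground fact $f$ of the support contributes the factor $1-\pi(f)$. The reduction increases $\Delta$ only by a constant. So $\mathcal X$ is hard.

For decidability, (P) lets us take $W$ finite, after enlarging $U$. Then $\psi(W)=\sum_i\pm\chi_{\mathcal X}(W+P_i)$ for a computable list of pendants $P_i$ at $A$. For each summand that is zero, keep the facts of $W$ that belong to one pattern witnessing this. Deleting all other facts of $W$ changes no summand. Hence it suffices to search over instances of a computable size. ∎

## 5 Tractability part

We prove Theorem 3.2 by induction on the width $r$, together with Lemma 5.6 below. A system of width $0$ has only finitely many facts in its support, and we declare it tractable. Assume from now on that $r\ge1$ and that both statements hold for smaller widths.

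**Lemma 5.1.** *A connected system $\mathcal B$ of width at most $r$ can be correctly declared tractable or hard. If it is declared tractable, it is rooted.*

*Proof.* If $\mathcal B$ is not rooted, declare it hard by Theorem 4.1. Otherwise, let $\beta$ be the block of a non-ground fact $f$, and let $\mathcal B[\beta]$ consist of the patterns inside $\beta$. This is a system once the elements of $f$ are added to the constants. Its width is less than $r$, since every fact of $\beta$ contains a common free element of the block, and that element occurs in $f$. Up to renaming, there are finitely many such systems.

If one of them is declared hard, so is $\mathcal B$, because we can restrict inputs to that block. Otherwise $\mathcal B$ is tractable. Indeed, $Z_{\mathcal B}(I,\pi)$ is the product of the values on the sets $I\cap\beta$. By Lemma A.1, this partition of $I$ can be found from a fixed finite table. ∎

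### 5.1 Expansions

An *expansion* of a system $\mathcal M$ over $C$ is a finite list of *terms* $(a,C',\mathcal M')$. Here $a$ is rational, $C'\supseteq C$, and $\mathcal M'$ is a system over $C'$. We require that, for every finite $U\supseteq C$ and every extended instance $W$ over $U$,

$$
\chi_{\mathcal M}(W)=\sum_{(a,C',\mathcal M')}a\sum_{\iota}\chi_{\iota\mathcal M'}(W).\tag{5.1}
$$

The inner sum is over injections $\iota:C'\to U$ that fix $C$, and $\iota\mathcal M'$ is the correspondingly renamed system. Expanding a term of an expansion gives another expansion.

**Lemma 5.2.** *One can compute an expansion of $\mathcal M$ in which each term, with $N=C'\setminus C$, has these properties:*

1. *Every pattern of $\mathcal M'$ is a pattern of $\mathcal M$ or a proper subset of a disconnected pattern of $\mathcal M$.*
2. *Every pattern of $\mathcal M$ contains a pattern of $\mathcal M'$.*
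3. *If a component, over $C$, of a pattern of $\mathcal M'$ avoids $N$, then it is the whole pattern.*

*Proof.* Let $\mathcal H$ represent, up to $C$-copies, the components of the disconnected patterns of $\mathcal M$. For $H\in\mathcal H$ and a set $S$ of free elements, let $\mathrm{hit}_{H,S}(W)$ indicate that no copy of $H$ in $W$ avoids $S$. Call $H$ *rare* in $W$ if it has such a hitting set $S$ of size at most $\ell$. A ground fact is thus rare exactly when it is absent.

Every minimal finite hitting set lies in $U$. Indeed, a copy of $H$ that avoids $S\cap U$ can be moved among the infinitely many pendant copies so that it avoids all of $S$. There are also at most $\ell^\ell$ minimal hitting sets of size at most $\ell$. This is the usual search tree bound, obtained by branching on the free elements of a copy that has not yet been hit.

Inclusion–exclusion therefore gives

$$
\mathrm{rare}_H=\sum_{\mathcal S}(-1)^{|\mathcal S|+1}\prod_{S\in\mathcal S}\Big(\mathrm{hit}_{H,S}\prod_{x\in S}\big(1-\mathrm{hit}_{H,S\setminus\{x\}}\big)\Big).\tag{5.2}
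$$

Here $\mathcal S$ ranges over nonempty families of at most $\ell^\ell$ subsets of $U\setminus C$, each of size at most $\ell$.

For $\mathcal R\subseteq\mathcal H$, form a family $\mathcal M_{\mathcal R}$ as follows. Keep the connected patterns of $\mathcal M$. From each disconnected pattern, delete the components that are not copies of members of $\mathcal R$. If $\mathcal R$ is exactly the set of rare members of $\mathcal H$, then $W$ contains a member of $\mathcal M$ if and only if it contains a member of $\mathcal M_{\mathcal R}$. This is because the deleted components can be restored one at a time, each avoiding the at most $\ell$ free elements already used. Hence

$$
\chi_{\mathcal M}=\sum_{\mathcal R\subseteq\mathcal H}\chi_{\mathcal M_{\mathcal R}}\prod_{H\in\mathcal R}\mathrm{rare}_H\prod_{H\notin\mathcal R}(1-\mathrm{rare}_H).
$$

Discard the zero summands in which $\emptyset\in\mathcal M_{\mathcal R}$. Substitute (5.2) and multiply out. In each resulting product, let $N$ be the union of all the chosen sets. Its size is bounded independently of $U$.

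Such a product forbids the members of $\mathcal M_{\mathcal R}$. For each factor $\mathrm{hit}_{H,S}$, it also forbids the copies of $H$ that avoid $S$. Let $\mathcal M'$ consist of the minimal forbidden sets. Grouping the products up to renaming of $N$ gives (5.1).

Properties 1 and 2 hold by construction. For property 3, the product has a factor $\mathrm{hit}_{H,S}$ with $S\subseteq N$ for each $H\in\mathcal R$. So a component that avoids $N$ is itself forbidden, and minimality applies. ∎

For such a term, let $\mathcal B$ consist of all $C$-copies of the patterns of $\mathcal M'$ that avoid $N$. We call $\mathcal B$ the *generic part* of the term. By property 3 it is a connected system over $C$. A set that avoids $N$ is a pattern of $\mathcal B$ exactly when it is a pattern of $\mathcal M'$. For every $\mathcal B$-pendant $P$,

$$
\chi_{\mathcal M'}(W+\omega P)=\chi_{\mathcal M'}(W)\,\chi_{\mathcal B}(P).\tag{5.3}
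$$

Indeed, a pattern that uses a fresh copy of $P$ has a component inside that copy. By property 3, it lies entirely inside that copy.

In general, a term $(a,C',\mathcal M')$ is *marked by $\mathcal B$* if $\mathcal B$ is a hard connected system over a subset of $C'$ and (5.3) holds for all $\mathcal B$-pendants. In that case

$$E_{\mathcal B}\chi_{\mathcal M'}=\chi_{\mathcal M'}.\tag{5.4}$$

### 5.2 Bounding the number of rounds

Start with a system $\mathcal M_0$ over $C_0$ of width at most $r$. Apply Lemma 5.2 repeatedly, and follow one branch

$$(C_0,\mathcal M_0),\ (C_1,\mathcal M_1),\ \dots,\ (C_m,\mathcal M_m).$$

Let $\mathcal B_j$ be the generic part of $\mathcal M_{j+1}$. It is a system over $C_j$. In this subsection we assume that every $\mathcal B_j$ is rooted.

The elements of $C_{j+1}\setminus C_j$ have *level* $j$. A set of facts is *$j$-regular* if it lies in one block of $\mathcal B_j$. A fact is *$j$-exposed* if it belongs to a pattern of $\mathcal M_m$ that is not $j$-regular.

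**Lemma 5.3.** *A pattern of $\mathcal M_k$ is $j$-regular for all but at most $\ell$ values $j<k$.*

*Proof.* We show by induction on $k$ that the number of exceptional values $j<k$, plus the number of elements of the pattern outside $C_k$, is at most $\ell$. A pattern of $\mathcal M_{k+1}$ is a subset of a pattern of $\mathcal M_k$, and passing to a subset increases neither quantity. If it has no element of level $k$, it is a pattern of $\mathcal B_k$ and is $k$-regular. Otherwise it has fewer elements outside $C_{k+1}$ than outside $C_k$. ∎

**Lemma 5.4.** *Let $g$ be $j$-exposed. For all but at most $2\ell$ values $i<j$, the facts in the $\mathcal B_i$-block of $g$ have a common element in $C_j\setminus C_i$.*

*Proof.* By Lemma 5.2(1), $g$ lies in a pattern $M'$ of $\mathcal M_{j+1}$ that is not $j$-regular. We claim that there are intersecting patterns $M,X\in\mathcal M_j$ such that $g\in M$ and $X$ is disconnected over $C_j$.

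If $M'$ is contained in a disconnected pattern of $\mathcal M_j$, take that pattern for both $M$ and $X$. Otherwise $M=M'$ is a pattern of $\mathcal M_j$. Apply Lemma 5.2(2) to a $C_j$-copy of $M$ with no element of level $j$. This shows that $M$ contains a pattern $H$ of $\mathcal B_j$.

Since $M$ is not $j$-regular, $H$ is a proper subset of $M$, so $H\notin\mathcal M_j$. A copy of $H$ with no element of level $j$ belongs to $\mathcal M_{j+1}$. By Lemma 5.2(1), that copy lies in a disconnected pattern of $\mathcal M_j$. Since $\mathcal M_j$ is closed under $C_j$-copies, $H$ itself lies in a disconnected pattern $X$ of $\mathcal M_j$. This proves the claim.

By Lemma 5.3, both $M$ and $X$ are $i$-regular for all but $2\ell$ values $i<j$. For these $i$ they lie in the $\mathcal B_i$-block of $g$. That block has at least two facts, so it has a common element $y\notin C_i$. Every fact of $X$ contains $y$, and $X$ is disconnected over $C_j$. Hence $y\in C_j$. ∎

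Define $w_0=0$ and $w_{k+1}=(r+1)w_k+2\ell+1$.

**Lemma 5.5.** *Let $m=w_{r+1}+1$. If a fact $f$ has no element in $C_m\setminus C_0$, then its $\mathcal M_m$-block is contained in its $\mathcal B_{m-1}$-block.*

*Proof.* A *walk* is a sequence of facts from the support of $\mathcal M_m$ in which consecutive facts lie in a common pattern. Every fact on a walk has at most $r$ elements outside $C_0$. We prove the following by induction on $k$.

> Let $w_k\le j<m$. Suppose a walk leads from a fact $f'$ to a $j$-exposed fact $g$, and $f'$ has no element with level in $[j-w_k,j)$. Then some fact on the walk has at least $k$ distinct elements with levels below $j$.

The case $k=0$ is trivial. For $k+1$, consider the $rw_k+2\ell+1$ integers $i$ in $[j-w_{k+1}+w_k,\ j)$. At most $2\ell$ of them are exceptions in Lemma 5.4. For at most $rw_k$ of them, $g$ has an element with level in $[i-w_k,i)$. Choose an $i$ of neither kind. Note that $i\ge w_k$.

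The $\mathcal B_i$-block of $g$ has a common element $y$ with level in $[i,j)$. The fact $f'$ does not contain $y$, so it lies outside this block. Follow the walk backwards from $g$, and let $g'$ be the last fact reached before the walk first leaves the block. Then $g'$ is $i$-exposed.

Apply the induction hypothesis, at level $i$, to the walk from $g$ to $g'$. Some fact on it has $k$ elements with levels below $i$. That fact also contains $y$, which completes the induction.

For $k=r+1$ and $j=m-1$ the conclusion is impossible. So no fact in the $\mathcal M_m$-block of $f$ is $(m-1)$-exposed. Every pattern in that block is then $(m-1)$-regular, and the lemma follows. ∎

**Lemma 5.6.** *For a system $\mathcal M$ of width at most $r$, one can compute an expansion in which every term is either declared tractable or supplied with a system that marks it. Every pattern of a term, or of a marking system, is a subset of a pattern of $\mathcal M$.*

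*Proof.* For width $0$, take $\mathcal M$ itself as the only term. For width $r$, apply Lemma 5.2 for $m=w_{r+1}+1$ rounds. After each round, apply Lemma 5.1 to the generic part. If it is declared hard, stop that branch, whose term is marked by (5.3).

On a branch that survives, all the $\mathcal B_j$ are rooted. Write $\mathcal M_m=\mathcal G\cup\mathcal N$, where $\mathcal G$ consists of the patterns in those blocks of $\mathcal M_m$ that are rooted over $C_m$, and $\mathcal N$ consists of the rest. The supports of $\mathcal G$ and $\mathcal N$ are disjoint, and $\mathcal G$ is connected.

We claim that $\mathcal N$ has width less than $r$. Suppose a fact $f$ in the support of $\mathcal M_m$ has $r$ elements outside $C_m$. Then it has no element in $C_m\setminus C_0$. By Lemma 5.5, its block lies in a rooted block of $\mathcal B_{m-1}$. The common element of that block occurs in $f$ and is outside $C_0$, so it is outside $C_m$. Thus $f$ lies in the support of $\mathcal G$, which proves the claim.

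Apply Lemma 5.1 to $\mathcal G$. If $\mathcal G$ is declared hard, it marks $\mathcal M_m$, because $\mathcal G$ is connected and $\mathcal G$-pendants do not affect $\chi_{\mathcal N}$.

Otherwise, expand $\mathcal N$ by induction and multiply each term $\mathcal N'$ by $\chi_{\mathcal G}$. The support of $\mathcal N'$ is disjoint from that of $\mathcal G$. If $\mathcal N'$ is tractable, so is $\mathcal G\cup\mathcal N'$, since its partition function is the product of the two. If $\mathcal N'$ is marked by $\mathcal B$, then so is $\mathcal G\cup\mathcal N'$, since $\mathcal B$-pendants lie in the support of $\mathcal N$.

Each step only passes to subsets of patterns and to copies over the current constants. This gives the last assertion. ∎

### 5.3 Removing the marked terms

We now complete the induction for Theorem 3.2. Compute the expansion of Lemma 5.6. For each marking system $\mathcal B$, run the test of Lemma 4.5 with $\mathcal X=\mathcal M$. If some test finds a nonzero value, declare $\mathcal M$ hard. This is correct by that lemma. Otherwise declare $\mathcal M$ tractable. It remains to justify this second answer.

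The problem $\mathrm{EVAL}(\mathcal M)$ can always be solved in polynomial time with a #P oracle. If some system is both tractable and hard, then every #P function is computable in polynomial time, and we are done. So assume that no system is both.

Given $(I,\pi)$, let $U$ consist of the constants of $\mathcal M$ and the elements of $I$. Put

$$\Theta=\prod(1-E_{\iota\mathcal B}),$$

where the product runs over all marked terms, with marking systems $\mathcal B$, and all their injections $\iota$ in (5.1). The factors commute, and (5.1) holds on all extended instances over $U$. We may therefore apply $\Theta$ to both sides. It acts as follows.

- It fixes $\chi_{\mathcal M}$, because all the tests gave zero and $\mathcal M$ is closed under renaming of its free elements.
- It fixes every tractable term. By Lemma 4.5, a nonzero value of $E_{\iota\mathcal B}$ on such a term would make that term hard.
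- It annihilates every marked term, by (5.4).

Hence (5.1) remains true when all marked terms are deleted. The operator $\Theta$ is used only to prove this identity and is never computed. Taking expectations gives

$$
Z_{\mathcal M}(I,\pi)=\sum_{(a,C',\mathcal M')\text{ tractable}}a\sum_\iota Z_{\iota\mathcal M'}(I,\pi).
$$

There are polynomially many summands, and each can be computed in polynomial time. This proves Theorem 3.2, and with it Theorem 3.1. ∎

## Appendix A: Two technical lemmas

The first lemma is a version of the standard argument for least supports, as in [12].

**Lemma A.1.** *Let $\mathcal M$ be a system over $C$, and let $f$ be a non-ground fact. Either the block of $f$ is rooted, or it contains every $C$-copy of $f$. Whether two facts lie in the same block depends only on the pair up to $C$-copies, and the resulting finite table is computable. In particular, rootedness is decidable.*

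*Proof.* Permutations fixing $C$ map blocks to blocks. Suppose the block $\beta$ of $f$ has no common free element. For distinct free elements $x,y$, choose $g_x,g_y\in\beta$ such that $g_x$ omits $x$ and $g_y$ omits $y$. Choose a third free element $z$ that occurs in neither fact.

The transposition $(x\,z)$ fixes $g_x$, so it preserves $\beta$. Likewise $(y\,z)$ preserves $\beta$, and hence so does $(x\,y)$. Every $C$-copy of $f$ is obtained by finitely many such transpositions. This proves the first assertion.

There are finitely many pairs and triples of facts up to $C$-copies. Start with the equal pairs and the pairs that lie in a common pattern, and close under transitivity using representatives of triples. This computes the table. The block of $f$ is rooted exactly when it does not contain a copy of $f$ that shares no free element with $f$. ∎

For two variables, the second lemma corresponds to the determinant lemma of Kenig and Suciu [15]. They also use the fact that a nonzero polynomial of low degree cannot vanish on a whole grid. For a multilinear polynomial $P$ and distinguished variables $x_1,\dots,x_k$, write subscripts for partial derivatives, and put

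$$
\begin{aligned}
\Gamma_2(P)&=PP_{12}-P_1P_2,\\
\Gamma_3(P)&=P^2P_{123}-P(P_1P_{23}+P_2P_{13}+P_3P_{12})+2P_1P_2P_3.
\end{aligned}
$$

**Lemma A.2.** *Let $P=\sum_Sh(S)\prod_{v\in S}x_v$ be a nonzero multilinear polynomial over $\mathbb Q$. Its irreducible factors involve disjoint sets of variables, and the following hold.*

*(a) Suppose $h(\emptyset)\ne0$. If $S$ is a minimal set with $h(S)=0$ and $|S|\ge2$, then all variables of $S$ occur in one irreducible factor.*

*(b) For $k\in\{2,3\}$, we have $\Gamma_k(P)\ne0$ if and only if $x_1,\dots,x_k$ all occur in one irreducible factor.*

*Proof.* Degrees in each variable add under multiplication, so the factors have disjoint variable sets $V_i$.

For (a), every variable of $S$ occurs in $P$, by minimality. The coefficient $h(S)$ is the product of the coefficients of the sets $S\cap V_i$ in the respective factors. One of these is zero, and then $h(S\cap V_i)=0$. Minimality gives $S\subseteq V_i$.

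For (b), we have $\Gamma_k(P)=P^k\,\partial_1\cdots\partial_k\log P$. The logarithmic derivative is a sum over the irreducible factors, and a factor that misses one of the $k$ variables contributes zero. Suppose an irreducible factor $P'$ involves all of them. Modulo $P'$, the polynomial $\Gamma_k(P')$ is a nonzero multiple of $\partial_1P'\cdots\partial_kP'$. This product is nonzero modulo $P'$, because $P'$ is prime and divides none of its nonzero partial derivatives. ∎
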